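\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{interior}}
\newcommand{\Td}{T_{\textnormal{disc}}}
\newcommand{\Tf}{T_{\textnormal{fat}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{idea}{Idea of the proof of Theorem~\ref{main}}

\title[Non-fattening at singularities with tame blow-ups]
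{Non-fattening of mean curvature flow at singularities with tame blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension and with no assumption on the singular set, that the
mean curvature flow of a closed embedded hypersurface can lose uniqueness at a given
time only if some blow-up at that time is itself non-unique, fattens infinitesimally,
or goes on to form a non-cylindrical singularity. This extends the theorem of
Hershkovits and White on singularities of mean convex type. We deduce uniqueness through
singularities whose tangent flows are conical in some directions and cylindrical in
others, and through certain non-isolated singularities, provided that the final cone
flows out by a single strictly stable expander. In $\RR^3$, the resulting criterion
involves only the conical ends of the tangent flows: cylindrical ends never cause fattening.
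\end{abstract}

\maketitle

\section{Introduction}

Singularities of geometric equations are usually studied by magnifying them, in the hope
that a question about the solution can be traded for a question about its blow-ups. This
paper makes such a trade for the question of whether mean curvature flow has a unique
continuation past a singular time.

The question is conveniently phrased in terms of the level set flow $t\mapsto F_t(X)$ of a
closed set $X\subseteq\RR^{n+1}$ \cite{ES,CGG}. It is the largest evolution of $X$ that
avoids all smooth compact flows initially disjoint from it, and it contains every Brakke
flow that starts in $X$ \cite{Ilm}. If $M$ is a smooth closed hypersurface, then $F_t(M)$ is
the classical flow until the first singular time. Afterwards it may fatten, that is, acquire
an interior, even when $M$ is a surface in $\RR^3$ \cite{IW}.

Two kinds of singularities have been studied from this point of view. Hershkovits and
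White \cite{HW} proved that uniqueness persists if the hypersurface moves in one direction
near each singular point. That hypothesis is now known to hold wherever a tangent flow is a
round cylinder of multiplicity one: see Choi, Haslhofer and Hershkovits \cite{CHH} for
surfaces, their paper with White \cite{CHHW} for necks, and Bamler and Lai \cite{BL} for the
general case. In a different direction, Chodosh, Daniels-Holgate and Schulze \cite{CDS}
considered hypersurfaces that are smooth except at finitely many points, where they are
modeled on smooth cones, and related fattening of the hypersurface to fattening of the cones.
(For initial sets that are rough but almost flat at all small scales, see \cite{Her}.)

The proofs in \cite{HW} and \cite{CDS} use barriers adapted to the singularity, which are
joined to the rest of the hypersurface across a region where the flow is smooth. They do not
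apply if cylindrical singularities accumulate at a point that is not of mean convex type, or if
the non-cylindrical singularities are not isolated. Even in $\RR^3$ they leave open the case
of a shrinker, other than the cylinder, with a cylindrical end. (Ilmanen conjectured that
there is no such shrinker; to our knowledge this is open.) One would like to replace the
case-by-case constructions by a general principle:
\begin{quote}
When an evolving hypersurface loses uniqueness, the cause is visible in a blow-up taken
at that time.
\end{quote}

Theorem~\ref{main} is a precise form of this principle. It holds in all dimensions, and it
contains the main theorem of \cite{HW}. In Theorem~\ref{conical} we verify its hypothesis for
a class of singularities that is defined using only the flow up to the singular time. The class
includes all cylindrical singularities, and it allows tangent flows with ends of mixed type,
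singular cones, and singular sets of positive dimension. For surfaces in $\RR^3$ we obtain a
criterion in terms of the conical ends of the tangent flows, together with a converse
(Theorem~\ref{surfaces}). Remark~\ref{limits} says what is not proved.

\section{The main result}

We begin by fixing terminology. Throughout, $n\ge2$, $M\subseteq\RR^{n+1}$ is a compact,
smoothly embedded hypersurface, $U$ is the compact region it bounds, and $U'=\overline{U^c}$.
Put $U(t)=F_t(U)$ and $U'(t)=F_t(U')$, and let $\UU$, $\UU'$ and $\FF$ be the spacetime tracks
of $U(t)$, $U'(t)$ and $F_t(M)$. The following notions are from \cite{HW}.

\begin{definition}
The {\bf outer} and {\bf inner flows} $M(t)$ and $M'(t)$ are the time slices of
$\partial\UU$ and $\partial\UU'$. The {\bf discrepancy time} $\Td$ is the infimum of the times
at which $M(t)$, $M'(t)$ and $F_t(M)$ are not all equal, and the {\bf fattening time} $\Tf$ is
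the infimum of the times at which $F_t(M)$ has an interior point.

A point $x\in M(T)$ is {\bf backwardly singular} if $M(\cdot)$ is not a smooth flow of embedded
hypersurfaces in $\BB(x,\eps)\times[T-\eps,T]$ for any $\eps>0$. We call the other points of
$M(T)$ {\bf smooth}. The point $x$ is of {\bf mean convex type} if, for some $\eps>0$,
\[
 U(t_2)\cap\BB(x,\eps)\subseteq U(t_1)\setminus M(t_1)
 \qquad\text{whenever } T-\eps\le t_1<t_2\le T.
\]
It is of {\bf mean concave type} if this holds with $t_1$ and $t_2$ exchanged in the inclusion.
\end{definition}

The three flows agree for $t\le\Td$, and $\Td\le\Tf$ \cite{HW}.

By a {\bf Brakke flow} we always mean a unit-regular, integral, $n$-dimensional Brakke flow
in $\RR^{n+1}$ with bounded area ratios, the bound being uniform along any sequence that we
consider. We use one letter $\NN$ for a Brakke flow and for its spacetime support, and we write
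$N(t)$ for the slices of the support. A point of $\NN$ is {\bf regular} if its Gaussian density is
one. It is {\bf cylindrical} if its tangent flows are round shrinking cylinders
$\mathbf{S}^{n-k}\times\RR^k$, $0\le k<n$, of multiplicity one. When Brakke flows converge,
so do their supports, and the convergence is smooth near each regular point of the limit
\cite{Ilm,W05}. The set $\partial\UU$ is the support of a Brakke flow $\MM$
(Proposition~\ref{outer}).

\begin{definition}
A {\bf blow-up} at $(x,T)$ is a Brakke flow $\NN$, defined for all $t\in\RR$, that is a limit of
the images of $\MM$ under maps
\[
 (y,t)\mapsto\big(r_i^{-1}(y-x_i),\,r_i^{-2}(t-T)\big),\qquad x_i\to x,\quad r_i\to0.
\]
The points $x_i$ are its {\bf centers}. If $x_i\equiv x$, then $\NN$ is a {\bf tangent flow}.
\end{definition}

On the regular part of a flow, $A$ is the second fundamental form, $H$ is the mean curvature,
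$\Delta$ is the Laplacian of the slices, and $\partial_t$ is the time derivative along the normal
motion.

\begin{definition}\label{infinitesimal}
A Brakke flow $\NN$ {\bf fattens infinitesimally} if there is a nonzero, upper semicontinuous
function $v$ on the regular part of $\NN\cap\{0<t\le1\}$ such that
\begin{equation}\label{eq:jacobi}
 0\le v\le\sqrt t+t|H|\qquad\text{and}\qquad(\partial_t-\Delta)v\le|A|^2v .
\end{equation}
The second inequality is in the viscosity sense: if $\phi$ is smooth, then
$(\partial_t-\Delta)\phi\le|A|^2v$ wherever $v-\phi$ has a local maximum relative to the domain of $v$.
\end{definition}

The two terms in the upper bound correspond to a normal displacement by $\sqrt t$ and to a
delay by $t$. The bound says, in a scale-invariant way, that $v$ starts from zero.

\begin{definition}\label{tame}
A Brakke flow $\NN$ is {\bf tame} if
\begin{enumerate}
\item\label{t1} every point of $\NN$ with $t>0$ is regular or cylindrical,
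\item\label{t2} $N(t)=F_t(N(0))$ for all $t>0$, and
\item\label{t3} $\NN$ does not fatten infinitesimally.
\end{enumerate}
A point $x\in M(T)$ is of {\bf tame type} if every blow-up at $(x,T)$ is tame.
\end{definition}

No condition is placed on the singularities or the multiplicity of $\NN$ at times $t\le0$.
Here is the main theorem.

\begin{theorem}\label{main}
Let $0<T\le\Td$ be finite. Suppose that the set of backwardly singular points of $M(T)$ is the
union of disjoint compact sets $S_1$ and $S_2$, where each point of $S_1$ is of mean convex or
mean concave type and each point of $S_2$ is of tame type. Then $T<\Td$, and hence $T<\Tf$.

In particular, if $\Td<\infty$, then at some backwardly singular point of $M(\Td)$ there is a
blow-up that differs from the level set flow of its time-zero slice, or fattens infinitesimally,
or has a non-cylindrical singularity at a positive time.
\end{theorem}

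The main theorem of \cite{HW} is the case $S_2=\emptyset$.

We next give a sufficient condition for tame type that does not refer to times after $T$. An
{\bf expander} is a smooth, properly embedded hypersurface $E$ of a Euclidean space whose mean
curvature vector at $p$ is $p^\perp/2$. It may be empty or disconnected. Its stability operator is
\[
 L=\Delta+\tfrac12\,p\cdot\nabla+|A|^2-\tfrac12 .
\]
We say that $E$ is {\bf strictly stable} if there is a $\sigma>0$ such that
\[
 -\int_E fLf\,e^{|p|^2/4}\ \ge\ \sigma\int_E f^2e^{|p|^2/4}\qquad\text{for all }f\in C_c^\infty(E).
\]

\begin{definition}\label{conical-type}
A point $x\in M(T)$ is of {\bf stable conical type} if it lies on a $C^1$ submanifold
$K\subseteq\RR^{n+1}$ of dimension less than $n$ (possibly $K=\{x\}$), with tangent space $P$
at $x$, such that every blow-up $\NN$ at $(x,T)$ with centers in $K$ has the following properties.
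\begin{enumerate}
\item\label{c1} $N(0)$ is a cone, and every point $(y,0)\in\NN$ with $y\notin P$ is regular or
cylindrical.
\item\label{c2} $F_1(N(0))=E\times P$ for a strictly stable expander $E\subseteq P^\perp$, and
$\Hh^n\llcorner F_t(N(0))\to\Hh^n\llcorner N(0)$ as $t\downarrow0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{conical}
Every point of stable conical type is of tame type. Consequently, if $0<T\le\Td$ and all
backwardly singular points of $M(T)$ are of stable conical type, then $T<\Td\le\Tf$.
\end{theorem}

This is proved in Section~\ref{conical-section}.

\begin{remark}
If $K=\{x\}$, then Definition~\ref{conical-type} is a condition on tangent flows. Cylindrical
points satisfy it with $E=\emptyset$, so Theorem~\ref{conical} contains the uniqueness result
\cite[Corollary~1.16]{BL}. The cone $N(0)$ need not be smooth away from its vertex, and other
singular points may accumulate at $x$.

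For an example with $\dim K=k>0$, let $T$ be the first singular time of a hypersurface that is
invariant under a compact group of rotations, and let $K$ be the orbit of $x$. For $t<0$, blow-ups with
centers in $K$ are then tangent flows at $x$. Suppose that these are modeled on
$\Sigma\times\RR^k$ with multiplicity one, where $\Sigma$ is smoothly asymptotic to a cone that is
a Lipschitz graph, as are the shrinkers of \cite{KKM}. Then $x$ is of stable conical type. Indeed,
$E$ is the graphical expander of \cite{EH}, and the vertical component $f>0$ of its normal satisfies
$Lf=-f/2$. Products of conical shrinkers with $\RR^k$ do occur as tangent flows of closed
hypersurfaces \cite{CLSZ}.
\end{remark}

For $n=2$, condition~\eqref{c1} always holds with $K=\{x\}$. By \cite{BK,Wang}, the time-zero slice
of a tangent flow consists of a smooth cone $C$, coming from the conical ends of the shrinker,
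and finitely many rays, coming from its cylindrical ends. We call $C$ the {\bf cone} of the tangent
flow. If $W$ and $W'$ are the two complementary closed regions with boundary $C$, then
$\partial F_1(W)$ and $\partial F_1(W')$ are stable expanders that are smoothly asymptotic to $C$,
and both equal $F_1(C)$ if $C$ does not fatten \cite[Theorem~8.21]{CCMS}. We say that $C$ is
{\bf nondegenerate} if they are strictly stable. If there are no conical ends, then $C=\{0\}$, which
counts as nondegenerate.

\begin{theorem}\label{surfaces}
Let $M\subseteq\RR^3$ and $0<T\le\Td$. Suppose that the cones of all tangent flows at time $T$
are nondegenerate.
\begin{enumerate}
\item If none of these cones fattens, then $T<\Td\le\Tf$.
\item If one of them fattens, at a point where all tangent flows have the same time-zero slice,
then $T=\Td=\Tf$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{surface-section}. The uniqueness assumed in the second part holds for
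asymptotically conical shrinkers \cite{CS}. According to the preprint \cite{OAI}, it holds at every
point when $T$ is the first singular time. In those cases the criterion is necessary and sufficient.

\begin{remark}\label{limits}
The ideal statement would be that $T=\Td$ if and only if some tangent flow at time $T$ fattens.
We do not prove this, nor do we address the conjecture of \cite{HW} that $\Td=\Tf$ in all dimensions.
Our results fall short of the ideal statement in two ways.

First, if a tangent flow is $\Sigma\times\RR^k$ with $\Sigma$ not round and $k>0$, the cross sections
may become singular at different times. A blow-up can then violate Definition~\ref{tame}\,\eqref{t1},
and Theorem~\ref{main} gives no information.

Second, we assume strict stability. The dichotomy in \cite{CDS} for isolated smooth cones is stated
without it. However, the barriers there are built from a positive Jacobi field of linear growth on the
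expander, and such a field forces strict stability: the spectrum of $L$ is discrete, and if it
contained $0$, then on some component the field would be a multiple of the ground state, which
decays. We keep the hypothesis explicit because we do not know how to produce such a field at a
turning point of a family of expanders.
\end{remark}

\begin{idea}
Take $T=0$. There are two ways to measure how far a point $(x,t)\in\FF$ is from the outer flow:
by its distance $d$ from $M(t)$, and by the time $\ell$ that separates it from a passage of the outer
flow through $x$. We maximize the scale-invariant quantity
\[
 g=\min\{d/\sqrt t,\ \ell/t\}
\]
over $\FF\cap\{0<t\le\tau\}$. Time translates of the outer flow are barriers, as in \cite{HW}, and this
forces $d/\sqrt t\le\ell/t$ at a positive maximum. Near a cylindrical point the hypersurface moves so
fast that the opposite inequality holds. Thus as $\tau\to0$ the maximum settles at a regular point of
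a blow-up. Dividing $d$ by the maximum value and taking a half-relaxed limit in the sense of Barles
and Perthame \cite{BP}, we obtain an infinitesimal fattening. No barrier is constructed near $S_2$.
\end{idea}

We say that a function $f$ has a {\bf backward maximum} on a spacetime set $\Aa$ at
$(x,t)\in\Aa$ if $f\le f(x,t)$ at all nearby points of $\Aa$ with time at most $t$. For smooth $f$
with $\nabla f\ne0$, let
\[
 \Phi[f]=f_t-|\nabla f|\operatorname{Div}\big(\nabla f/|\nabla f|\big).
\]
The known facts that we use are collected in the appendices.

\begin{proof}[Proof of Theorem~\ref{main}]
Translate time so that $T=0$. Then $\MM\subseteq\FF$, with equality for $t\le0$. Let
\[
 d(x,t)=\dist(x,M(t)),\qquad \ell(x,t)=\inf\{|t-s|:x\in M(s)\}.
\]
These functions take values in $[0,\infty]$. Because $\MM$ is closed, they are lower semicontinuous
and vanish exactly on $\MM$.

Let $w:\Oo\to\RR$ be the defining function for $\MM$ given by Proposition~\ref{defining}. Choose a
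bounded open set $\Omega\supseteq S_2$ with $\overline\Omega\cap S_1=\emptyset$, so small that
$|w|=d$ at the points of $\Oo$ with $x$ near $\overline\Omega$. For $(x,t)\in\FF$ with $t>0$ small,
define
\[
 g(x,t)=\begin{cases}\min\{d/\sqrt t,\ \ell/t\}&\text{if }x\in\Omega,\\
 |w|/\sqrt t&\text{if }x\notin\Omega.\end{cases}
\]
Then $g=0$ exactly on $\MM$. We will show that $g\equiv0$ for small $t$.

\begin{claim}\label{away}
Each point of $(M(0)\setminus S_2)\times\{0\}$ has a neighborhood in which
$g=|w|/\sqrt t\le C\sqrt t$, and in which $g$ has no positive backward maximum on $\FF$.
\end{claim}

\begin{proof}
Near a smooth point the hypersurface moves with bounded speed, so $d\le C\ell$. Hence
$d/\sqrt t\le\ell/t$ there when $t$ is small. This proves the formula for $g$.

We next show that, for all large $\alpha$, the function $e^{-\alpha t}|w|$ has no positive backward
maximum on $\FF$ near the given point. If the point is smooth, then $\Phi[w]$ is smooth and vanishes on
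$\{w=0\}$, so $|\Phi[w]|\le C|w|$. Thus for $\alpha>C$ we have $\Phi[e^{-\alpha t}|w|]<0$ where $w\ne0$,
and Theorem~\ref{weak}\,\eqref{w-test} applies. If the point is in $S_1$, suppose that there is such a
maximum at $(y,s)$, and put $c=w(y,s)$. Then $|w|<|c|$ at nearby points of $\FF$ with $t<s$. Near
$(y,s)$, the set $\{w=c\}$ is a time translate of $\MM$, and it meets $\FF$ at time $s$ but not
before. This contradicts Theorem~\ref{weak}\,\eqref{w-local}.

The function $e^{-\alpha t}\sqrt t$ is increasing for small $t$. So a positive backward maximum of
$|w|/\sqrt t$ would also be one of $e^{-\alpha t}|w|$, and there is none.

It remains to prove that $|w|\le Ct$ on $\FF$. Near a smooth point, this follows by comparison with
spheres of a fixed radius on either side of $M(0)$. In particular it holds over $\partial\Omega$ for
small $t$. By what we have just shown and by compactness, if $\alpha$ is large and $s$ is small, then
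the maximum of $e^{-\alpha t}|w|$ on $\FF\cap\{x\notin\Omega,\ 0\le t\le s\}$ is either zero or attained
over $\partial\Omega$. This gives the bound near $S_1$ as well.
\end{proof}

Now consider any sequence $(x_i,t_i)\in\FF$ with $t_i>0$, $t_i\to0$ and $x_i\to x\in S_2$. Apply
the maps
\begin{equation}\label{eq:rescale}
 (y,t)\mapsto\big((y-x_i)/\sqrt{t_i},\ t/t_i\big),
\end{equation}
which take $(x_i,t_i)$ to $O:=(0,1)$. Let $\MM_i$ and $\FF_i$ be the images of $\MM$ and $\FF$, and define
$d_i$ and $\ell_i$ from $\MM_i$ as above. On each compact subset of $\{t>0\}$, for large $i$, the
function $g$ is transformed into $g_i=\min\{d_i/\sqrt t,\ell_i/t\}$.

Pass to a subsequence so that $\MM_i$ converges to a blow-up $\NN$, which is tame, and so that
$\FF_i$ converges to a weak set flow. That weak set flow agrees with $\NN$ for $t<0$, and therefore
also for $t=0$ (Theorem~\ref{weak}\,\eqref{w-basic}). By Definition~\ref{tame}\,\eqref{t2},
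\begin{equation}\label{eq:same}
 \FF_i\to\NN .
\end{equation}
In particular $O\in\NN$, and $O$ is regular or cylindrical.

Near a regular point $X$ of $\NN$, the function $d_i$ is the absolute value of a signed distance
function. These signed distances converge smoothly, and the time derivative of their limit at $X$ is
$\pm H(X)$. Integrating along segments in the time direction, we see that for each $\eps>0$,
\begin{equation}\label{eq:speed}
 d_i\le(|H(X)|+\eps)\,\ell_i\quad\text{in a neighborhood of $X$, for large $i$.}
\end{equation}
(Where $\ell_i$ is not small, this holds simply because $d_i$ is small.)

\begin{claim}\label{near}
For large $i$, one of the following holds in a fixed neighborhood of $O$.
\begin{enumerate}
\item[(a)] $O$ is regular, $H(O)=0$, and $d_i\le\ell_i/2$.
\item[(b)] $O$ is regular, $H(O)\ne0$, $\MM_i$ is the graph $\{t=u_i(y)\}$ of a continuous function,
and $\ell_i=|t-u_i(y)|$.
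\item[(c)] $O$ is cylindrical, $\MM_i$ and $\ell_i$ are as in \textnormal{(b)}, and $\ell_i\le d_i/2$.
\end{enumerate}
In each case $g_i$ is continuous near $O$, and $g_i(O)\to0$.
\end{claim}

\begin{proof}
Case (a) follows from \eqref{eq:speed}. In the other two cases there are a ball $\BB=\BB(0,r)$ and a
$\delta>0$ such that $\MM_i\cap(\BB\times(1-3\delta,1+3\delta))$ is the graph of a continuous function
$u_i:\BB\to(1-\delta,1+\delta)$ with $u_i(0)\to1$. This comes from the implicit function theorem in
case (b) and from Lemma~\ref{graph} in case (c). It follows that $\ell_i=|t-u_i(y)|$ on
$\BB\times(1-\delta,1+\delta)$.

In case (c), the same lemma lets us assume that $u_i$ is $\frac12$-Lipschitz. Let $(y,t)$ be close
to $O$. If a point $y'$ of $M_i(t)$ nearest to $y$ lies in $\BB$, then
$\ell_i=|u_i(y')-u_i(y)|\le d_i/2$. Otherwise $d_i\ge r/2$, while $\ell_i\le r/4$.

Thus near $O$ we have $g_i=d_i/\sqrt t$ in case (a) and $g_i=\ell_i/t$ in case (c), and in case (b)
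both $d_i$ and $\ell_i$ are continuous. The last assertion follows.
\end{proof}

Claims~\ref{away} and~\ref{near} apply to a subsequence of any sequence in $\FF$ whose times decrease
to $0$. Hence if we put $g=0$ at $t=0$, then $g$ is continuous on the compact set
$\FF\cap\{0\le t\le\tau\}$ for some $\tau>0$.

Suppose that $g$ does not vanish identically on this set for any $\tau>0$. Let $(x_i,t_i)$ maximize $g$
on $\FF\cap\{0\le t\le1/i\}$, and let $\eta_i>0$ be the maximum value. Then $\eta_i\to0$. By
Claim~\ref{away}, a subsequence of the $x_i$ converges to a point of $S_2$. Rescaling by
\eqref{eq:rescale} and passing to a subsequence as above, we have
\begin{equation}\label{eq:max}
 g_i\le\eta_i=g_i(O)\quad\text{on }\FF_i\cap\{0<t\le1\},
\end{equation}
within any given compact subset of $\{t>0\}$, for large $i$.

\begin{claim}\label{regular}
For large $i$, $d_i(O)=\eta_i$. Moreover, $O$ is a regular point of $\NN$.
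\end{claim}

\begin{proof}
If $d_i(O)\ne\eta_i$, then $\ell_i(O)=\eta_i<d_i(O)$, so we are in case (b) or (c). By lower
semicontinuity, $d_i/\sqrt t>\eta_i$ in some neighborhood of $O$. By \eqref{eq:max}, every point $(y,t)$
of $\FF_i$ in that neighborhood with $t<1$ satisfies
\[
 |t-u_i(y)|=\ell_i(y,t)\le\eta_i t<\eta_i .
\]
One of the time translates $\{t=u_i(y)\pm\eta_i\}$ of $\MM_i$ passes through $O$. We have shown that,
near $O$, it is disjoint from $\FF_i$ for $t<1$. This contradicts Theorem~\ref{weak}\,\eqref{w-local}.

Hence $0<\eta_i=d_i(O)\le\ell_i(O)$, which rules out case (c).
\end{proof}

For a regular point $X$ of $\NN\cap\{0<t\le1\}$, let $v(X)$ be the largest limit of
$d_i(Y_i)/\eta_i$, taken over all subsequences and all points $Y_i\in\FF_i\cap\{t\le1\}$ that
converge to $X$. By a diagonal argument, the largest limit exists and $v$ is upper semicontinuous.

\begin{claim}
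The function $v$ is nonzero and satisfies \eqref{eq:jacobi}.
\end{claim}

\begin{proof}
By Claim~\ref{regular}, $v(O)\ge1$. By \eqref{eq:max}, at each $Y_i$ either $d_i\le\eta_i\sqrt t$ or
$\ell_i\le\eta_it$. Together with \eqref{eq:speed}, this gives $0\le v\le\max\{\sqrt t,t|H|\}$.

Suppose that $v-\phi$ has a local maximum at $X$. We may assume that the maximum is strict, that
$\phi(X)=v(X)$, and that $\phi$ is smooth on a spacetime neighborhood of $X$. If $v(X)=0$, then $\phi$ has a
local minimum on $\NN\cap\{t\le1\}$ at $X$, so $(\partial_t-\Delta)\phi\le0$ there, as required.

Now let $v(X)>0$, and pass to a subsequence that realizes $v(X)$. Let $Q$ be a small compact
neighborhood of $X$, and let $Y_i$ maximize $d_i/\eta_i-\phi$ on $\FF_i\cap Q\cap\{t\le1\}$. The lower
limit of the maximum values is at least $0$. By \eqref{eq:same}, any limit point $Y$ of the $Y_i$ lies
in $\NN$, and it satisfies $v(Y)-\phi(Y)\ge0$. Hence $Y_i\to X$ and $d_i(Y_i)/\eta_i\to v(X)$. In
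particular $d_i(Y_i)>0$, so near $Y_i$ the function $d_i$ is a smooth signed distance. By
Theorem~\ref{weak}\,\eqref{w-test} and Lemma~\ref{linearization},
\[
 0\le\eta_i^{-1}\,\Phi[d_i-\eta_i\phi](Y_i)\longrightarrow\big(|A|^2v-(\partial_t-\Delta)\phi\big)(X).
 \qedhere
\]
\end{proof}

Thus $\NN$ fattens infinitesimally, although it is tame. This contradiction shows that there is a
$\tau>0$ such that $F_t(M)=M(t)$ for $0\le t\le\tau$.

It remains to consider the inner flow. By Theorem~\ref{weak}\,\eqref{w-level}, for $t<\tau$ the complement
of $\UU'$ is $\UU\setminus\FF=\interior(\UU)$. Hence $M'(t)$ consists of those $x\in M(t)$ for which $(x,t)$ is
in the closure of $\interior(\UU)$. Suppose that there are points $(x_i,t_i)\in\MM$ outside this closure,
with $t_i\downarrow0$ and $x_i\to x$. If $x\notin S_2$, then for large $i$ there are points with $w>0$
arbitrarily near $(x_i,t_i)$, which is a contradiction. If $x\in S_2$, rescale by \eqref{eq:rescale}.
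Since $O$ is regular or cylindrical for $\NN$, the point $(x_i,t_i)$ is regular or cylindrical for $\MM$
when $i$ is large (Lemma~\ref{graph}). So it is a limit of regular points, and these lie in the closure
of $\interior(\UU)$ by Proposition~\ref{outer}. This is again a contradiction. Therefore
$M'(t)=M(t)=F_t(M)$ for all small $t>0$.
\end{proof}

\begin{remark}
Condition~\eqref{t2} of Definition~\ref{tame} was used only to obtain \eqref{eq:same}. So if the blow-ups
at points of $S_2$ satisfy conditions \eqref{t1} and \eqref{t3}, then $T<\Td$ \emph{if and only if}
$\FF$ and $\MM$ have the same limit along every blow-up sequence at those points.
\end{remark}

\section{Stable conical type implies tame type}\label{conical-section}

This section proves Theorem~\ref{conical}. A blow-up at a point of stable conical type is either an
expanding flow or a convex one, according to how far its centers are from $K$. We show that both
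kinds are tame. Write $J=\partial_t-\Delta-|A|^2$.

\begin{lemma}\label{supersolution}
Let $I=(0,1]$, or let $I=(0,b)$ with $b\le1$. Suppose that all points of $\NN\cap\{t\in I\}$ are regular,
and that this set carries a smooth function $V>0$ with $JV>0$ such that $\{\sqrt t+t|H|\ge\eps V\}$ is
compact for every $\eps>0$. Then every upper semicontinuous $v$ satisfying \eqref{eq:jacobi} vanishes
for $t\in I$.
\end{lemma}

\begin{proof}
Otherwise $v/V$ attains a maximum $c>0$. Using $cV$ as a test function at that point gives $JV\le0$.
\end{proof}

\begin{lemma}\label{convex}
The empty flow, static planes of multiplicity one, and asymptotically cylindrical flows
(see Theorem~\ref{BL}) are tame.
\end{lemma}

\begin{proof}
Each nonempty flow $\NN$ in the list is a convex translator, or else it is the product of a Euclidean
space with a compact convex flow that shrinks to a round point. This gives
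Definition~\ref{tame}\,\eqref{t1}. It also shows that $|A|^2\le C$ for $0\le t\le b$ whenever $b$ is less
than the extinction time. Since $(\partial_t-\Delta)(|x|^2+2nt)=0$, the function
\[
 V=e^{(C+1)t}(1+|x|^2+2nt)
\]
satisfies $JV>0$ there. If the extinction time exceeds $1$, apply Lemma~\ref{supersolution} to $V$.
Otherwise apply it to $V/(b-t)$ for each $b>0$ less than the extinction time. This proves \eqref{t3}.

For \eqref{t2}, by Theorem~\ref{weak}\,\eqref{w-far} it suffices to cover $\{t>0\}\setminus\NN$ by
flows whose time-zero slices are at positive distance from $N(0)$. If $N(0)$ is empty there is nothing
to prove. For a plane, use parallel planes. If $0$ is the extinction time, then $N(0)$ is an affine
subspace of dimension less than $n$, and we use the shrinking cylinders around it.

In the remaining case, $N(0)$ bounds a convex set with interior, and we put the origin in that interior.
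By convexity, $\lambda N(0)$ is at positive distance from $N(0)$ for $\lambda\ne1$. Let
$(y,t)\notin\NN$ with $t>0$. The point $(\lambda y,\lambda^2t)$ is enclosed by $\NN$ when $\lambda$ is
small. It is not enclosed when $\lambda$ is large, because the flow either becomes extinct or lies in a
halfspace that recedes at constant speed. So it lies on $\NN$ for some $\lambda\ne1$. Thus the
parabolic dilates of $\NN$ give the required covering.
\end{proof}

The next lemma allows the curvature of $E$ to be unbounded, which may happen along the cylindrical
directions of the cone.

\begin{lemma}\label{expander}
Let $E$ be a strictly stable expander such that, outside a compact set,
\begin{equation}\label{eq:far}
 |A|\le C\big(|H|+|p|^{-1}\big)\qquad\text{and}\qquad|\nabla H|\le C\big(H^2+|p|^{-2}\big).
\end{equation}
Then there are a $\kappa>0$ and a smooth function $\Psi>0$ on $E$ such that $L\Psi<-\kappa\Psi$ and such
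that $\Psi/(1+|H|)\to\infty$ as $|p|\to\infty$.
\end{lemma}

\begin{proof}
Let $m=\dim E$ and $L_0=\Delta+\frac12p\cdot\nabla$. On any expander,
\[
 L_0H=-(|A|^2+\tfrac12)H,\qquad L_0|p|^2=2m+|p|^2,\qquad|H|\le|p|/2 .
\]
Put $h_0=(\eps^2+H^2)^{1/2}$. Then
\[
 Lh_0=\frac{\eps^2|A|^2-H^2-\eps^2/2}{h_0}+\frac{\eps^2|\nabla H|^2}{h_0^3}.
\]
Where \eqref{eq:far} holds and $|p|\ge1/\eps$, we have $|A|\le Ch_0$ and $|\nabla H|\le Ch_0^2$, with $C$
independent of $\eps$. Hence $Lh_0\le(C\eps^2-\frac12)h_0$ there. Fix $\eps$ so that $Lh_0\le-h_0/3$
outside a compact set. In the same region, $|\nabla\log h_0|\le Ch_0\le C|p|$. So for $0<\beta<1$, the
function $h=|p|^\beta h_0$ satisfies
\[
 \frac{Lh}{h}\le-\frac13+\frac{\beta(2m+|p|^2)}{2|p|^2}+\frac{2\beta|\nabla\log h_0|}{|p|}
 \le-\frac13+C\beta .
\]
Fix $\beta$ so that $Lh\le-h/4$ outside a compact set. Modify $h$ on a compact set so that it is smooth and
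positive on all of $E$. Note that $h/(1+|H|)\to\infty$.

We may assume that the constant $\sigma$ in the definition of strict stability is at most $1/4$. No
component of $E$ is compact, so the exhaustion argument of \cite{FS} gives a function $\psi>0$ on $E$ with
$L\psi=-\sigma\psi$. Let $\Psi=\psi+\delta h$. Outside a compact set that does not depend on $\delta$, we have
$L\Psi\le-\sigma\Psi$. On that compact set, $L\Psi<-\frac\sigma2\Psi$ if $\delta>0$ is small. Take
$\kappa=\sigma/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conical}]
Let $x$, $K$ and $P$ be as in Definition~\ref{conical-type}, and let $k=\dim P$. First let $\NN$ be a blow-up
with centers in $K$. Since $N(0)$ is a cone,
\[
 N(t)\subseteq F_t(N(0))=\sqrt t\,E\times P\qquad(t>0).
\]

\setcounter{claim}{0}
\begin{claim}\label{mult}
For $t>0$, $\NN$ is the flow $\sqrt t\,E\times P$ with multiplicity one.
\end{claim}

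To prove this, let $E_0$ be a component of $E$. By the constancy theorem and Brakke's inequality, $\NN$ has a
constant integer multiplicity $\theta(t)\ge0$ on $\sqrt t\,E_0\times P$ for almost every $t$, and $\theta$ is
nonincreasing.

Let $\mu$ be a subsequential limit of $\Hh^n\llcorner(\sqrt t\,E_0\times P)$ as $t\downarrow0$. Then
$\mu\le\Hh^n\llcorner N(0)$. Also $\mu\ne0$, because the area of a flow in a ball at time $1$ is controlled
by its area in a larger ball at earlier times. The set $P$ and the set of cylindrical points have dimension
at most $n-1$ \cite{W97}, so the support of $\mu$ contains a point $y$ such that $(y,0)$ is regular.

Near $(y,0)$, the flow $\NN$ is a single smooth sheet of multiplicity one. For $t>0$ this sheet lies in
$\sqrt t\,E_1\times P$ for one component $E_1$ of $E$. As $t\downarrow0$, its area measure accounts for all of
$\Hh^n\llcorner N(0)$ near $y$. If $E_1$ were different from $E_0$, the convergence in
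Definition~\ref{conical-type}\,\eqref{c2} would force $\mu$ to vanish near $y$. Hence $E_1=E_0$, and
$\theta(t)=1$ for small $t$. By unit regularity, $\theta$ cannot drop from $1$ to $0$. This proves
Claim~\ref{mult}.

\begin{claim}\label{centered}
$\NN$ is tame.
\end{claim}

By Claim~\ref{mult}, only Definition~\ref{tame}\,\eqref{t3} needs proof. If $y$ is a unit vector in
$P^\perp$, then $(y,0)$ is regular, cylindrical, or not in $\NN$. In each case, using Lemma~\ref{graph} in the
cylindrical one,
\[
 |A|\le C(1+|H|)\qquad\text{and}\qquad|\nabla H|\le C(1+H^2)
\]
at all regular points near $(y,0)$. By compactness of the unit sphere, these estimates hold with one
constant at the points $(p/|p|,|p|^{-2})$, for all $p\in E$ with $|p|$ large. After scaling, they become
\eqref{eq:far}.

Let $\Psi$ and $\kappa$ be given by Lemma~\ref{expander}. At the point $(\sqrt t\,p,z)$ of $N(t)$, where
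$p\in E$ and $z\in P$, put
\[
 V=t^{1/2-\kappa}\,\Psi(p)\,(1+|z|^2+2kt).
\]
Along the normal motion, $p$ has velocity $-p^\top/(2t)$. The last factor solves the heat equation on $P$.
Therefore
\[
 JV=t^{-1/2-\kappa}\,(-L\Psi-\kappa\Psi)\,(1+|z|^2+2kt)>0 .
\]
Furthermore,
\[
 \frac{\sqrt t+t|H|}{V}\le t^\kappa\,\frac{1+|H_E(p)|}{\Psi(p)\,(1+|z|^2)} .
\]
So Lemma~\ref{supersolution} applies with $I=(0,1]$. This proves Claim~\ref{centered}.

Finally, consider an arbitrary blow-up at $(x,T)$, with centers $x_i$ and scales $r_i$. Let $y_i$ be a point
of $K$ nearest to $x_i$, and let $\rho_i=|x_i-y_i|$. If $\rho_i/r_i$ is bounded along a subsequence, then
the blow-up is a spatial translate of one with centers in $K$, so it is tame. Otherwise $r_i/\rho_i\to0$.
Pass to a subsequence so that the rescalings with centers $y_i$ and scales $\rho_i$ converge to a blow-up
$\NN$, and so that $(x_i-y_i)/\rho_i$ converges to a unit vector $y$. Then $y\in P^\perp$, so $(y,0)$ is
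regular, cylindrical, or not in $\NN$. By Lemma~\ref{second}, the original blow-up is one of the flows in
Lemma~\ref{convex}, and again it is tame.

The second assertion of the theorem now follows from Theorem~\ref{main}.
\end{proof}

\section{Surfaces in $\RR^3$}\label{surface-section}

In this section we prove Theorem~\ref{surfaces}. We use the following result of Bamler and Kleiner
\cite[Theorems~1.1, 1.2 and~1.10]{BK}, which builds on work of Wang \cite{Wang}. Every tangent flow $\NN$
of the outer flow is given for $t<0$ by a smooth embedded shrinker of multiplicity one with finitely many
ends. Each end is smoothly asymptotic, with multiplicity one, either to the cone over a simple closed curve
in the unit sphere or to a round cylinder around a ray. These cones and rays meet only at the origin.

Thus $N(0)=C\cup\Lambda$, where $C$ is the cone of $\NN$ and $\Lambda$ is the union of the rays. The point
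$(y,0)$ is regular if $y\in C\setminus\{0\}$, and it is cylindrical if $y\in\Lambda\setminus\{0\}$.

\begin{lemma}\label{rays}
If $Y\subseteq\RR^3$ is a closed cone containing the origin and $\Lambda$ is a finite union of rays from the
origin, then $F_t(Y\cup\Lambda)=F_t(Y)$ for $t>0$.
\end{lemma}

\begin{proof}
Let $\Aa$ be the closure of $\{(y,t):t>0,\ y\in F_t(Y\cup\Lambda)\}$. It is a weak set flow, so it suffices to
show that its initial slice lies in $Y$. If not, there are points $y_i\in F_{t_i}(Y\cup\Lambda)$ with
$t_i\downarrow0$ and $y_i\to y\in\Lambda\setminus Y$. Rescale about $(y_i,0)$ at scale $\sqrt{t_i}$. In the limit
we obtain a weak set flow that starts in a line and is nonempty at time $1$. But the level set flow of a
line vanishes instantly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surfaces}]
Suppose that $C$ does not fatten. By Lemma~\ref{rays}, $F_1(N(0))=F_1(C)$. This set is either empty or a
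strictly stable expander that is smoothly asymptotic to $C$. In particular it has quadratic area growth,
and the convergence of measures in Definition~\ref{conical-type} holds. So if no cone fattens, then every
point of $M(T)$ is of stable conical type, and the first assertion follows from Theorem~\ref{conical}.

The proof of the second assertion adapts the fattening barrier of \cite{CDS}. Put the point in question at the
spacetime origin, and let $C\cup\Lambda$ be the common time-zero slice of its tangent flows. All limit
points of $r^{-1}M(0)$ as $r\to0$ lie in $C\cup\Lambda$. So each component of the complement of
$C\cup\Lambda$ is of one of two kinds: either each of its compact subsets is disjoint from $r^{-1}U'(0)$ for
all small $r$, or each is disjoint from $r^{-1}U(0)$ for all small $r$. Let $W$ and $W'$ be the closures of
the unions of the components of the first and second kind. The points of $C\setminus\{0\}$ are regular, so by
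Proposition~\ref{outer} the two sides of $C$ are of different kinds. Hence $\partial W=\partial W'=C$. The limit
points of $r^{-1}U'(0)$ lie in $W'\cup\Lambda$, so by Lemma~\ref{rays},
\begin{equation}\label{eq:outside}
 \text{all limit points of $t^{-1/2}U'(t)$ as $t\downarrow0$ lie in $F_1(W')$.}
\end{equation}

Let $B$ be a closed ball in the interior of $F_1(C)=F_1(W)\cap F_1(W')$. We will show that
$\sqrt t\,B\subseteq U(t)$ for small $t>0$. The same argument gives $\sqrt t\,B\subseteq U'(t)$. Then
$F_t(M)=U(t)\cap U'(t)$ has an interior, which proves the theorem.

The expander $E=\partial F_1(W)$ is smoothly asymptotic to $C$, so it satisfies \eqref{eq:far}, it has a
tubular neighborhood of fixed width, and $|A|\to0$ at infinity. Let $\Psi$ be given by
Lemma~\ref{expander}. Choose a constant $c>0$ so large that $|A|^2<1/4$ on $\{\Psi\ge c\}$. Then $Lc<-c/4$ on
that set, and $\{\Psi\le c\}$ is compact. Extend $\Psi$ to the tubular neighborhood so that it is constant along
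normals. For small $\eta>0$, let $D$ be the closed set obtained from $F_1(W)$ by removing the collar
\[
 \big\{p:\dist(p,E)<\eta\min\{\Psi(p),c\}\big\}.
\]
Let $\rho(\cdot,t)$ be the signed distance to $\sqrt t\,E$, positive inside $F_t(W)$. Let $(y,t)$ be a point with
$y\in\sqrt t\,\partial D$, and let $\zeta$ be whichever of $\Psi$ and $c$ is smaller at $y/\sqrt t$. By
Lemma~\ref{linearization} and scaling, at that point
\begin{equation}\label{eq:barrier}
 \Phi\big[\rho-\eta\sqrt t\,\zeta(y/\sqrt t)\big]=t^{-1/2}\big(\eta L\zeta+O(\eta^2)\big),
\end{equation}
with a uniform error term. Fix $\eta$ so small that this is always negative and that $B\subseteq D$.

By comparison with large spheres, the distance from $p\in F_1(C)$ to $E$ tends to zero as $|p|\to\infty$. So we
can choose $R$ such that $B\subseteq\BB(0,R)$ and such that $D\cap\partial\BB(0,R)$ is disjoint from $F_1(W')$. By
\eqref{eq:outside}, there is a $\tau>0$ such that
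\begin{equation}\label{eq:rim}
 U'(t)\cap\sqrt t\,\big(D\cap\partial\BB(0,R)\big)=\emptyset\qquad(0<t\le\tau).
\end{equation}

For $\delta>0$, let $Y_\delta=\{y:\dist(y,U(0))\ge\delta\}$. Then $F_t(Y_\delta)\subseteq U'(t)$. Since $0\in U(0)$, the set
$F_t(Y_\delta)$ is disjoint from $\sqrt t\,(D\cap\overline{\BB(0,R)})$ for $t$ near $0$. Suppose that the two sets first meet
at a point $(y,t)$ with $t\le\tau$. By \eqref{eq:rim}, $|y|<R\sqrt t$. Each point of the flow of $Y_\delta$ at time $t$
is a limit of earlier points. It follows that $y\in\sqrt t\,\partial D$, and that the function in brackets in
\eqref{eq:barrier} has a backward maximum on that flow at $(y,t)$. This contradicts
Theorem~\ref{weak}\,\eqref{w-test}.

Hence for $0<t\le\tau$, the ball $\sqrt t\,B$ is disjoint from every $F_t(Y_\delta)$. By
Theorem~\ref{weak}\,\eqref{w-level}, applied to the initial function $\min\{\dist(\cdot,U(0)),1\}$, these sets cover the
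complement of $U(t)$. Therefore $\sqrt t\,B\subseteq U(t)$.
\end{proof}

\appendix

\section{Weak set flows}

A {\bf weak set flow} is a closed subset of spacetime that remains disjoint from every smooth flow of closed
hypersurfaces from which it is disjoint at some time. One defines weak set flows in an open subset of
$\RR^{n+1}$ in the same way.

\begin{theorem}\label{weak}
\leavevmode
\begin{enumerate}
\item\label{w-basic} Level set flows, supports of Brakke flows, and Hausdorff limits of weak set flows are weak set
flows. A weak set flow is contained, from any time $s$ on, in the level set flow of its slice at time $s$. Its slice
at time $t>s$ lies within distance $\sqrt{2n(t-s)}$ of its slice at time $s$.
\item\label{w-level} If a viscosity solution of the level set equation is initially continuous and constant outside
a compact set, then its level sets and its closed sublevel and superlevel sets move by level set flow. In particular,
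$\UU\cup\UU'$ is all of spacetime and $\UU\cap\UU'=\FF$.
\item\label{w-local} If two weak set flows in an open ball are disjoint for $a\le t<b$, then they are disjoint at time $b$.
\item\label{w-far} Two weak set flows in $\RR^{n+1}$ that are initially at positive distance from each other remain disjoint.
\item\label{w-test} If a smooth function $f$ has a backward maximum on a weak set flow at a point $X$ after the initial
time, and if $\nabla f(X)\ne0$, then $\Phi[f](X)\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For \eqref{w-basic} and \eqref{w-level}, see \cite{ES,CGG,Ilm,HW2}. Assertion~\eqref{w-local} is Ilmanen's localized
avoidance principle \cite[Theorem~C.3]{CCMS}, applied in small balls after adjoining the complement of the given ball
to both flows. Assertion~\eqref{w-far} is the main theorem of \cite{W24}. If \eqref{w-test} failed at $X=(x_0,t_0)$, then for
small $\eps>0$ the function $\tilde f=f+\eps(t-t_0)$ would satisfy $\Phi[\tilde f]<0$ near $X$. Then
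$\{\tilde f\ge f(X)\}$ would be a weak set flow near $X$ that first meets the given one at time $t_0$, contrary to
\eqref{w-local}.
\end{proof}

\begin{lemma}\label{linearization}
Let $\rho$ be a signed distance function of a smooth mean curvature flow, and let $\phi$ be a smooth function on
spacetime. As $\eta\to0$, at points where $\rho=O(\eta)$,
\[
 \Phi[\rho-\eta\phi]=|A|^2\rho-\eta\,(\partial_t-\Delta)\phi+O(\eta^2).
\]
Here $|A|^2$ and $(\partial_t-\Delta)\phi$ are evaluated at the nearest point of the hypersurface. The error is
controlled by local bounds for the curvature and for the derivatives of $\phi$ up to order three.
\end{lemma}

\begin{proof}
Let $f=\rho-\eta\phi$ and $\xi=\nabla f/|\nabla f|=\nabla\rho+O(\eta)$. Then
$\Phi[f]=f_t-\operatorname{tr}D^2f+D^2f(\xi,\xi)$. The formula for the curvatures of parallel hypersurfaces gives
$\rho_t-\operatorname{tr}D^2\rho=|A|^2\rho+O(\rho^2)$. Since $D^2\rho(\nabla\rho,\cdot)=0$, we have $D^2\rho(\xi,\xi)=O(\eta^2)$.
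Finally, along a mean curvature flow with unit normal $\nu$,
\[
 (\partial_t-\Delta)\phi=\phi_t-\operatorname{tr}D^2\phi+D^2\phi(\nu,\nu).\qedhere
\]
\end{proof}

\section{The outer flow}

The two propositions in this appendix are extracted from \cite{HW}.

\begin{proposition}\label{outer}
The set $\partial\UU$ is the support of a Brakke flow $\MM$. Near each regular point of $\MM$, the set $\UU$ contains
exactly one of the two sides of $\MM$.
\end{proposition}

\begin{proof}
The flow is constructed in \cite[Appendix~B]{HW}. One takes smooth compact regions $U_j$ that decrease to $U$ and
contain $U$ in their interiors, and $\MM$ is a limit of Brakke flows $\MM_j$ that start from $\partial U_j$ and satisfy
\[
 \partial\big(\interior F_t(U_j)\big)\subseteq M_j(t).
\]
Let $(y,s)$ be a regular point. Since $\MM=\partial\UU$, each side of $\MM$ is locally inside or outside $\UU$, and at
least one is outside. Suppose that both are. By smooth convergence, a short segment normal to $M(s)$ at $y$ meets $M_j(s)$
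exactly once for large $j$. But $y$ is in the interior of $F_s(U_j)$, and the endpoints of the segment are outside
$F_s(U_j)$ for large $j$ because $\bigcap_jF_s(U_j)=U(s)$. So the segment meets $M_j(s)$ on both sides of $y$, a
contradiction.
\end{proof}

\begin{proposition}\label{defining}
In the setting of Theorem~\ref{main}, with $T=0$, there is a continuous function $w$ on a spacetime neighborhood $\Oo$
of $(M(0)\setminus S_2)\times\{0\}$ such that $\{w=0\}=\MM\cap\Oo$, $\{w\ge0\}=\UU\cap\Oo$, and the following hold.
\begin{enumerate}
\item Near each point of $S_1\times\{0\}$, $w=\pm(u(x)-t)$ for a continuous function $u$.
\item Near each smooth point of $M(0)$, $w$ is smooth and $\nabla w\ne0$.
\item $|w(x,t)|=\dist(x,M(t))$ whenever $x$ lies in a certain neighborhood of $S_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
This function is constructed in the proof of the main theorem of \cite{HW}. We recall the steps, none of which
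requires $S_2$ to be empty. Because $T\le\Td$, the forward regularity theorem of \cite[Appendix~B]{HW} shows that near each
smooth point the outer flow is smooth on a two-sided time interval, with $\UU$ on exactly one side.

Choose a small open neighborhood $G$ of $S_1$, with $\overline G\cap S_2=\emptyset$, whose boundary is smooth and transverse to
$M(0)$. If $G$ is small enough, then on the closure of each of its components the sets $U(t)$ are strictly nested for
$-\eps\le t\le0$. By the strong maximum principle, $H\ne0$ at the smooth points of $M(0)\cap\overline G$. So strict nesting
persists on $\partial G$ for $|t|\le\delta$, and hence, by avoidance, on all of $\overline G$. It follows that the arrival
time $u$ is well defined and continuous near $M(0)\cap G$. (These are Claims~1 and~2 in that proof.)

Let $f=u-t$ on the mean convex components and $f=t-u$ on the mean concave ones. Let $\rho$ be the signed distance to
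$M(t)$, positive in $U(t)$, and let $\chi:\RR^{n+1}\to[0,1]$ be a cutoff function that is supported in $G$ and equals $1$ near
$S_1$. Then $w=\chi f+(1-\chi)\rho$ has the stated properties.
\end{proof}

\section{Cylindrical points}

An ancient Brakke flow is {\bf asymptotically cylindrical} if its tangent flow at $-\infty$ is a round cylinder
$\mathbf{S}^{n-k}\times\RR^k$, $0\le k<n$, of multiplicity one. A regular point $Y$ has an
{\bf $\eps$-canonical neighborhood} if $H(Y)\ne0$ and if the flow, centered at $Y$ and dilated by $|H(Y)|$, is
$\eps$-close in $C^{[1/\eps]}$ on $\BB(0,1/\eps)\times[-1/\eps,0]$ to an asymptotically cylindrical flow.

\begin{theorem}[Bamler and Lai {\cite[Theorems 1.2, 1.10 and 1.15]{BL}}]\label{BL}
\leavevmode
\begin{enumerate}
\item An asymptotically cylindrical flow is convex, noncollapsed, and smooth until it becomes extinct. Up to a Euclidean
factor, it is a round sphere, an ancient oval, a bowl soliton, or a flying wing translator.
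\item\label{bl2} A limit of such flows is asymptotically cylindrical, a plane of multiplicity one, or empty.
\item\label{bl3} For every small $\eps>0$ the following holds. Suppose that a Brakke flow is, at time $s$ and scale $r$,
sufficiently close in the smooth sense to a multiplicity-one cylinder $\mathbf{S}^{n-k}(\sqrt{2(n-k)}\,r)\times\RR^k$ with $x$ on
its axis. Then in $\BB(x,r)\times[s,s+r^2/\eps]$ its support is the graph $\{t=u(y)\}$ of a continuous function on $\BB(x,r)$, its
singular points are cylindrical, and its regular points have $\eps$-canonical neighborhoods.
\end{enumerate}
\end{theorem}

Ancient noncollapsed flows are noncollapsed with a universal constant \cite{HK2}. So the curvature estimate of Haslhofer and
Kleiner \cite{HK} has the following consequence. If $Y$ has an $\eps$-canonical neighborhood with $\eps$ small, then in a backward
parabolic ball of radius $c/|H(Y)|$ at $Y$ the flow is a single smooth sheet, and
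\begin{equation}\label{eq:HK}
 |A|\le C|H(Y)|,\qquad|\nabla A|\le C|H(Y)|^2
\end{equation}
there. The constants $c$ and $C$ depend only on $n$.

\begin{lemma}\label{graph}
Let $\MM_i\to\NN$ be Brakke flows, and let $X=(x_0,t_0)$ be a cylindrical point of $\NN$. Then there are a ball $\BB$ centered
at $x_0$ and a $\delta>0$ such that, for large $i$, the set $\MM_i\cap(\BB\times(t_0-3\delta,t_0+3\delta))$ is the graph of a
$\frac12$-Lipschitz function $u_i:\BB\to(t_0-\delta,t_0+\delta)$, and $u_i(x_0)\to t_0$. Every point of this graph is regular or
cylindrical, and at the regular points $|A|\le C|H|$ and $|\nabla H|\le CH^2$.
\end{lemma}

\begin{proof}
For small $r$, Theorem~\ref{BL}\,\eqref{bl3} applies at time $t_0-r^2$ and scale $r$ to $\NN$, and by smooth convergence it
applies to $\MM_i$ for large $i$. Let $u$ and $u_i$ be the resulting functions. Since the supports converge and $u$ is continuous,
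$u_i\to u$ locally uniformly. In view of \eqref{eq:HK}, only the Lipschitz bound remains to be proved.

If $Y_i\in\MM_i$ are regular points that converge to $X$, then $|H(Y_i)|\to\infty$. For otherwise, by \eqref{eq:HK}, the Gaussian
density ratios at $Y_i$ would be close to $1$ at a fixed small scale along a subsequence, and so would the density of $\NN$
at $X$. Hence if $\BB$ is small and $i$ is large, then $|\nabla u_i|=1/|H|\le\frac12$ at the regular points over $\BB$. The singular
points project to a closed set of dimension at most $n-1$ \cite{W97}, which misses almost every line in any given direction.
Since $u_i$ is continuous, it is $\frac12$-Lipschitz on $\BB$.
\end{proof}

For a constant sequence of flows, the next lemma is \cite[Theorem~1.12]{BL}.

\begin{lemma}\label{second}
Let $\MM_i\to\NN$ be Brakke flows, and let $X_i\to X$, where $X$ is regular, cylindrical, or not in $\NN$. Let $\NN'$ be a limit of
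parabolic dilations of $\MM_i$ about $X_i$ by factors tending to infinity. Then $\NN'$ is empty, a static plane of multiplicity
one, or asymptotically cylindrical.
\end{lemma}

\begin{proof}
We may assume that $X$ is cylindrical and that $\NN'$ is nonempty, the other cases being clear. In some compact region of
spacetime, the dilated flows then have spacetime mass bounded below, while $\iint H^2$ is bounded above by Brakke's inequality.
Their singular sets have measure zero. So, after passing to a subsequence, they have regular points $Y_i\to Y$ with $|H(Y_i)|$
bounded. By Theorem~\ref{BL}\,\eqref{bl3}, applied at smaller and smaller scales around $X$, the points $Y_i$ have
$\eps_i$-canonical neighborhoods with $\eps_i\to0$.

If $H(Y_i)\to0$, then by \eqref{eq:HK} the flow $\NN'$ is a plane of multiplicity one before the time of $Y$. Otherwise, before that
time it is a limit of asymptotically cylindrical flows, and Theorem~\ref{BL}\,\eqref{bl2} applies. Being asymptotically cylindrical
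depends only on the distant past. A flow that is a plane of multiplicity one in the distant past remains so, by monotonicity and
unit regularity.
\end{proof}

\end{document}
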